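# Stable blowup for the complex Ginzburg–Landau equation beyond the subcritical range, and blowup for all parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Hou, Nguyen and Wang proved stability of a logarithmically corrected blowup for the complex Ginzburg–Landau equation in $\mathbb R^d$. Their theorem concerns subcritical parameters and nowhere vanishing data close to the profile. We prove $L^\infty$-stable blowup, in every dimension, for an open set of parameters that contains the subcritical range, explicit arcs of the critical curve, and part of the supercritical range. In the supercritical part the attractor is an exactly self-similar solution, which we construct. In the subcritical range and on the critical arcs, the result applies to every large multiple of a generic smooth function. We also prove that blowup solutions exist for all parameter values.

## 1. Introduction

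Let $d\ge1$, $p>1$ and $\beta,\delta,\gamma\in\mathbb R$. We consider mild solutions of
$$\psi_t=(1+i\beta)\Delta\psi+(1+i\delta)|\psi|^{p-1}\psi-\gamma\psi,\qquad \psi(0)=\psi_0\in L^\infty(\mathbb R^d).\tag{1.1}$$
The parameters are called subcritical, critical or supercritical according as
$$\flat=p-\delta^2-(p+1)\beta\delta$$
is positive, zero or negative.

### Known results

**Subcritical range.** Zaag [Z] (for $\beta=0$) and Masmoudi–Zaag [MaZ] constructed a stable blowup solution with length scale $\sqrt{(T-t)|\log(T-t)|}$. Their proofs are written for $d=1$, and the asymptotics were refined in [DNZ1]. Chen, Hou, Nguyen and Wang [CHNW] proved stability in every dimension. Their data do not vanish, and after rescaling they are close to the profile in weighted Sobolev norms.

**Critical curve.** Nouaili–Zaag [NZ] (for $\beta=0$) and Duong–Nouaili–Zaag [DNZ2] constructed a stable solution with length scale $\sqrt{T-t}\,|\log(T-t)|^{1/4}$ when $(p-2)\delta^2<p(2p-1)$. The proof in [DNZ2] is for $d=1$, with a remark that it extends to higher dimensions. For $p=3$, formal analyses go back to Hocking–Stewartson [HS] and Popp et al. [PSKK].

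**Supercritical range.** Duong–Nouaili–Zaag [DNZ3] constructed flat blowup solutions for $\beta=0$, $d=1$ and every $\delta$. These are expected to be unstable. They describe the existence of blowup for general supercritical parameters as open. On the line $\beta=\delta$, solutions of negative energy blow up [CDW], but that argument gives no profile.

Dahne and Figueras [DF] gave computer-assisted constructions of self-similar solutions when the coefficient of the nonlinearity is purely imaginary. That case is not of the form (1.1).

### New results

Put
$$m=\frac1{p-1},\quad \kappa=m^m,\quad a=1+i\delta,\quad \nu=1+i\beta,\quad A=1+\delta^2,\quad k=m(p\beta+\delta),$$
$$\mu=4m\flat,\qquad \Gamma_1=32Ak^2,\qquad \Gamma_2=8A\beta(3k-\beta),\qquad \Gamma=\Gamma_1+d\,\Gamma_2 .$$
For a polynomial $P\ge0$ let $F_P=\kappa(1+P)^{-ma}$, and let $F=F_{|z|^2}$.

Call $(\beta,\delta)$ **admissible** if $\flat>0$, or if $\flat=0$ and $\Gamma>0$. On the critical curve,
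$$k=\frac{p^2+\delta^2}{(p^2-1)\delta}\ne0,\qquad \Gamma=8Ak^2\big(4+d\varrho(3-\varrho)\big),\qquad \varrho=\frac{(p-1)(p-\delta^2)}{p^2+\delta^2}<1 .$$
Thus all critical points with $\delta^2\le p$ are admissible in every dimension. For $d=1$, the condition $\Gamma>0$ is exactly that of [DNZ2].

**Theorem A (self-similar profile).** Let $(\beta_0,\delta_0)$ be critical and admissible. Let $(\beta,\delta)$ be sufficiently close to it, with $\flat<0$, and put $b_*=-\mu/\Gamma>0$. Then there are $\omega\in\mathbb R$ and a radial $C^2$ solution $Q$ of
$$\nu\Delta Q-\tfrac12y\cdot\nabla Q-(ma+i\omega)Q+a|Q|^{p-1}Q=0\tag{1.2}$$
such that
$$\|Q-F(\sqrt{b_*}\,\cdot)\|_\infty=O(b_*),\qquad \omega=-2mdA\beta\, b_*+O(b_*^2),\qquad \sup_y|y|^{2m}|Q(y)|<\infty .$$

Throughout, $h=T-t$ and $s=-\log h$. We say that $\psi$ has **standard blowup** if it blows up at a finite time $T$, at a single point $\xi$, and there is a real function $\alpha(s)$ such that
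$$U(y,s)=h^{ma}e^{-i\alpha(s)}\psi(\xi+\sqrt h\,y,t)$$
behaves as follows as $s\to\infty$, uniformly in $y\in\mathbb R^d$.

| | $U(y,s)$ | $\alpha(s)$ |
|---|---|---|
| $\flat>0$ | $F\big(y/(\mu s)^{1/2}\big)+O(s^{-1}\log s)$ | $-\frac{dA\beta}{2\flat}\log s+\alpha_\infty+O(s^{-1}\log s)$ |
| $\flat=0$ | $F\big(y/(2\Gamma s)^{1/4}\big)+O(s^{-1/2})$ | $-4mdA\beta\sqrt{s/(2\Gamma)}+O(\log s)$ |
| $\flat<0$ | $Q(y)+O(e^{-cb_*^2s})$ | $\omega s+\alpha_\infty+O(e^{-cb_*^2s})$ |

A bounded, uniformly continuous $f:\mathbb R^d\to\mathbb C$ is a **single peak** if there is a point $x_0$ such that

- $\sup_{|x-x_0|\ge r}|f|<|f(x_0)|$ for every $r>0$;
- $f$ is smooth near $x_0$, and $\nabla^2|f|(x_0)$ is negative definite.

Single peaks form an open dense subset of the Schwartz class. They may have zeros or compact support.

**Theorem B (stable blowup).** Let $(\beta_0,\delta_0)$ be admissible, let $\gamma\in\mathbb R$, and let $f$ be a single peak.

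1. For every sufficiently large $\lambda$ there is $r>0$ such that the solution has standard blowup whenever
$$\|\psi_0-\lambda f\|_\infty+|\beta-\beta_0|+|\delta-\delta_0|<r .$$
The blowup time and point are continuous at $(\lambda f,\beta_0,\delta_0)$.
2. If $d=1$, there is a neighbourhood of $(\beta_0,\delta_0)$, independent of $f$ and $\lambda$, with the following property. For each $(\beta,\delta)$ in it and all sufficiently large $\lambda$, all data in an $L^\infty$ neighbourhood of $\lambda f$ have standard blowup.
3. For $\gamma=0$ and $(\beta,\delta)$ as in Theorem A, all data sufficiently close to $Q$ in $L^\infty$ have standard blowup.

**Theorem C (all parameters).** Let $d,p,\beta,\delta,\gamma$ be arbitrary. Let $P$ be a homogeneous polynomial of even degree $n\ge4$ that is positive away from $0$. For every small $T>0$ there is $\psi_0\in C_c^\infty(\mathbb R^d)$ whose solution blows up at time $T$, only at the origin, and satisfies, for some $c>0$,
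$$\big\|(T-t)^{ma}\psi\big((T-t)^{1/n}\,\cdot\,,t\big)-F_P\big\|_\infty\le C(T-t)^c .$$

**What is new.**

- Theorems A and B give an open set of blowup data, with rate and profile, for supercritical parameters. For example, they apply in every dimension when $\beta=0$ and $\delta^2$ is slightly larger than $p$. To my knowledge no such result was known, even for $d=1$.
- The critical case is proved in every dimension. For $d=1$, the number $(p-1)/\sqrt{2\Gamma}$ equals the constant $b_{cri}$ of [DNZ2]. For $\beta\neq0$ this constant depends on $d$, and so does the admissibility condition.
- In the subcritical range the data need not be close to the profile, and they may vanish. With a modulated scale, as in [CHNW], the $L^\infty$ error is $O(1/s)$ for all $p$; see (6.1). The exponent in [CHNW] is $\min\{1,4/(p-1)\}$.
- Theorem C settles the existence question of [DNZ3] for all parameters and dimensions, with a prescribed profile that may be nonradial.

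We claim no stability for supercritical parameters far from the admissible arcs. We also do not reprove the global weighted Sobolev estimate for amplitude and phase in [CHNW], since the phase is undefined at zeros.

**Method and credits.** We iterate one renormalization step, in the spirit of [BKL]. The step is a contraction modulo finitely many Taylor coefficients at the blowup point. Using Taylor coefficients and the damping of high derivatives in place of spectral theory is the idea of [HNW, CHNW]. Here it is localized and applied to differences of solutions, through a two-norm estimate of Lasota–Yorke type. The shooting argument is that of [BK, MeZ]. Comparison with the ODE for small diffusion goes back to [FL]. The three regimes all come from one matrix equation, derived in Section 5:
$$B_s\approx-\mu B^2-\Gamma_1B^3-\Gamma_2(\operatorname{tr}B)B^2 .$$

## 2. Two local estimates

Write $N(\psi)=a|\psi|^{p-1}\psi$. This is a $C^1$ map of $\mathbb C=\mathbb R^2$, smooth away from $0$, and $|DN(\psi)|\le p|a||\psi|^{p-1}$. Solutions continue as long as they are bounded. For $t>0$ they are continuous, and smooth where they do not vanish. We use the rescaled equation
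$$\Psi_t=\epsilon\nu\Delta\Psi+N(\Psi)-g\Psi,\qquad 0<\epsilon\le1.\tag{2.1}$$

The kernel $G_t$ of $e^{t\nu\Delta}$ satisfies
$$\|G_t\|_{L^1}\le c_0,\qquad \|\nabla G_t\|_{L^1}\le Ct^{-1/2},\qquad \|\nabla^jG_t\|_{L^1(|z|>r)}\le C_{j,r}.$$
Constants are uniform for $(\beta,\delta)$ in a fixed bounded set and $\gamma$ in a fixed bounded interval containing $0$. We write $\mathbb B_r=\{|z|<r\}$.

**Lemma 1.** Let $\mathcal O'\subset\mathcal O$ be open sets with $\operatorname{dist}(\mathcal O',\mathcal O^c)\ge r$, and let $t_1\le1$. Let $w$ be a bounded solution on $\mathcal O\times(0,t_1)$ of
$$w_t=\epsilon\nu\Delta w+Mw+R,\qquad w(0)=w_0,\tag{2.2}$$
where $M(z,t)$ is a real-linear map of $\mathbb C$. Let $|\cdot|_{\mathcal O}$ be the supremum over $\mathcal O\times(0,t_1)$, and put $\mathcal I=\exp\big(c_0\int_0^{t_1}\sup_{z\in\mathcal O}|M|\,dt\big)$. Then
$$|w|_{\mathcal O'}\le C\mathcal I\big(|w_0|_{\mathcal O}+|R|_{\mathcal O}+\sqrt\epsilon\,|w|_{\mathcal O}\big).\tag{2.3}$$
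Suppose further that $\nabla^{j-1}w$ and $\nabla^jw$ solve (2.2) with the same $M$ and with sources $R_{j-1}$ and $R_j$. Then
$$|\nabla^jw|_{\mathcal O'}\le C\mathcal I\Big(|\nabla^jw_0|_{\mathcal O}+|R_j|_{\mathcal O}+|R_{j-1}|_{\mathcal O}+(1+|M|_{\mathcal O})|\nabla^{j-1}w|_{\mathcal O}\Big).\tag{2.4}$$
The constants depend on $r$ and $j$, but not on $\epsilon$ or $M$.

*Proof.* Take a cutoff $\chi$ supported in $\mathcal O$ and equal to $1$ on the $r/3$-neighbourhood of $\mathcal O'$. Then
$$(\partial_t-\epsilon\nu\Delta)(\chi w)=M\chi w+\chi R-2\epsilon\nu\operatorname{div}(w\nabla\chi)+\epsilon\nu w\Delta\chi .\tag{2.5}$$
In Duhamel's formula the last two terms contribute at most $C\sqrt\epsilon|w|_{\mathcal O}$. Gronwall's inequality gives (2.3).

These two terms are supported at distance at least $r/3$ from $\mathcal O'$. Differentiating Duhamel's formula therefore gives
$$\sqrt\epsilon\,|\nabla w|_{\mathcal O'}\le C\big(|\nabla w_0|_{\mathcal O}+|w|_{\mathcal O}+|Mw+R|_{\mathcal O}\big).$$
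Apply this to $\nabla^{j-1}w$, to bound $\sqrt\epsilon\,\nabla^jw$ on a set intermediate between $\mathcal O'$ and $\mathcal O$. Then apply (2.3) to $\nabla^jw$ on that set. This gives (2.4). ∎

The next lemma is a version of the criterion of Giga and Kohn [GK].

**Lemma 2.** Let $\psi$ solve (1.1). Suppose that $c_0|a||\psi|^{p-1}\le \frac m4(T-t)^{-1}$ for $x$ near $x_1$ and $t_1\le t<T$. Then $\psi$ is bounded near $x_1$ as $t\to T$.

*Proof.* Suppose $|\psi|\le C(T-t)^{-\sigma}$ on a small ball about $x_1$. Let $\chi$ be a cutoff in that ball, and put $Y(t)=\|\chi\psi(t)\|_\infty$. By (2.5) with $\epsilon=1$,
$$Y(t)\le C(T-t)^{-\sigma'}+\int_{t_1}^tq\,Y\,dt',\qquad q=c_0\Big(|\gamma|+|a|\sup_{\operatorname{supp}\chi}|\psi|^{p-1}\Big),$$
for any $\sigma'\ge\max(0,\sigma-\frac14)$.

Start with $\sigma=m$ and $\sigma'=\max(\frac m2,m-\frac14)$. Since $q\le C+\frac m4(T-t)^{-1}$, Gronwall's inequality gives $Y\le C(T-t)^{-\sigma'}$. As $\sigma'<m$, the function $q$ is integrable on smaller balls. Each repetition now replaces $\sigma$ by $\max(0,\sigma-\frac14)$, so we reach $\sigma=0$ in finitely many steps. ∎

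## 3. One renormalization step

Fix an even $n\ge2$ and a compact set $\mathcal P$ of homogeneous polynomials of degree $n$ that are positive away from $0$.

The nonzero solutions of $\Psi_t=N(\Psi)$ are $\kappa(v-t)^{-ma}e^{im\varphi}$, with $v,\varphi$ real and independent of $t$. Put
$$\Psi^P=\kappa(1-t+P)^{-ma},\qquad (Z_\rho\Psi)(z)=\rho^{ma}\Psi(\rho^{1/n}z,1-\rho).$$
Then $Z_\rho\Psi^P=F_P$.

If $W$ is close to $F_P$ near $0$, write $W=\kappa v^{-ma}e^{im\varphi}$ there, with $v$ close to $1+P$ and $\varphi$ close to $0$. Define
$$J(W)=\big(\text{Taylor polynomial of $v$ of degree $n$ at }0,\ \ \varphi(0)\big).$$
We use the norms
$$|w|_{j,r}=\|w\|_{L^\infty(\mathbb R^d)}+\|w\|_{C^j(\mathbb B_r)},\qquad \|w\|_r=|w|_{K-1,r}+\vartheta\sup_{\mathbb B_r}|\nabla^Kw| .$$
Here $\vartheta$ is chosen below. With $C_1=pm|a|$, we fix an integer $K\ge\max\{n+8,\ n(c_0C_1+1)\}$ for the whole parameter range. It does not depend on $\mathcal P$.

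**Proposition 3.** There are $\theta,\vartheta,\eta_1\in(0,1)$ and $C$ with the following property. Let $P\in\mathcal P$, and suppose that
$$\epsilon,\ \ |g_i|,\ \ \|W_i-F_P\|_1\ \le\eta_1\qquad(i=1,2).$$
Then the solutions $\Psi_i$ of (2.1) with $g=g_i$ and data $W_i$ exist on $[0,1-\theta^2]$. With $\mathrm{err}=|g_1|+|g_2|$, they satisfy
$$\|Z_\rho\Psi_1-Z_\rho\Psi_2\|_{1/2}\le C\big(\|W_1-W_2\|_1+\mathrm{err}\big)\qquad(\theta^2\le\rho\le1),\tag{3.1}$$
$$\|Z_\rho\Psi_1-Z_\rho\Psi_2\|_{3}\le\tfrac14\|W_1-W_2\|_1+C\big(|J(W_1)-J(W_2)|+\mathrm{err}\big)\qquad(\theta^2\le\rho\le\theta).\tag{3.2}$$
Both estimates also hold with $W_2=F_P$, $\Psi_2=\Psi^P$ and $\mathrm{err}=\epsilon+|g_1|$.

*Proof.* In this proof $C$ is independent of $\theta$, while $C_\theta$ may depend on it. We assume $3\theta^{1/n}\le\frac12$. We also assume that $\epsilon$, $|g_i|$ and $|W_i-F_P|_{K,1}$ are at most $\eta$, where $\eta$ is small depending on $\theta$.

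*Step 1: rough bounds.* The function $\Psi^P$ solves (2.1) up to an error of size $C_\theta\eta$. By Gronwall's inequality, $\Psi_i$ exists on $[0,1-\theta^2]$ and $|\Psi_i-\Psi^P|\le C_\theta\eta$. On $\mathbb B_1$, the values of $\Psi_i$ therefore stay in a compact subset of $\mathbb C\setminus\{0\}$.

For $j\geq1$, the derivative $\nabla^j\Psi_i$ solves (2.2) with potential $DN(\Psi_i)-g_i$ and a source involving only derivatives of order less than $j$. Induction with (2.4) on shrinking balls gives $\|\Psi_i(t)\|_{C^K(\mathbb B_{0.9})}\le C_\theta$.

The difference $w=\Psi_1-\Psi_2$ solves (2.2) with
$$M=\int_0^1DN(\Psi_2+\sigma w)\,d\sigma,\qquad |M(t)|_{K,0.9}\le C_\theta,\qquad |R(t)|_{K,0.9}\le C_\theta\,\mathrm{err}.$$
The same induction for this linear equation gives
$$|w(t)|_{j,0.8}\le C_\theta\big(|w_0|_{j,1}+\mathrm{err}\big),\qquad 0\le j\le K.\tag{3.3}$$
This proves (3.1).

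Put $M^0=DN(\Psi^P)$. Applying (3.3) to the pairs $(\Psi_i,\Psi^P)$, and using the continuity of $DN$, we get
$$\|M-M^0\|_{C^K(\mathbb B_{0.8})}\le C_\theta\eta,\qquad |M|\le\frac{C_1}{1-t+P(z)}+1\quad\text{on }\mathbb R^d.\tag{3.4}$$

By linearity, the part of $w$ generated by $R$ contributes at most $C_\theta\,\mathrm{err}$ to (3.2). From now on $w$ denotes the solution of (2.2) with $R=0$ and $w_0=W_1-W_2$, and $\theta^2\le\rho\le\theta$.

*Step 2: the linearized ODE.* Let $w^0_t=M^0w^0$ with $w^0(0)=w_0$. On $\mathbb B_1$ write
$$w_0=mF_P\Big(-\frac{a\dot v}{1+P}+i\dot\varphi\Big)$$
with real functions $\dot v,\dot\varphi$. Linearizing the explicit ODE flow gives
$$Z_\rho w^0(z)=mF_P(z)\Big(-\frac{a\,\rho^{-1}\dot v(\rho^{1/n}z)}{1+P(z)}+i\dot\varphi(\rho^{1/n}z)\Big).$$

Let $\dot J$ consist of the $n$-jet of $\dot v$ at $0$ and of $\dot\varphi(0)$. Then $\dot J=DJ(F_P)w_0$, so
$$|\dot J|\le|J(W_1)-J(W_2)|+C\eta|w_0|_{K,1}.$$
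If $\dot J=0$, Taylor's theorem bounds $Z_\rho w^0$ in $C^{K-1}(\mathbb B_3)$ by $C\rho^{1/n}|w_0|_{K-1,1}$. It also gives
$$|Z_\rho w^0(z)|\le C\rho^{1/n}|z|(1+|z|)^{-nm}|w_0|_{K-1,1}\qquad(|z|<\rho^{-1/n}).$$
In general we first subtract the Taylor polynomials. With $c=\min(m,1/n)$, this yields
$$\|Z_\rho w^0\|_{C^{K-1}(\mathbb B_3)}+\sup_{|z|<\rho^{-1/n}}|Z_\rho w^0|\le C\theta^c|w_0|_{K-1,1}+C_\theta|\dot J| .$$

*Step 3: comparison near the origin.* We have
$$(w-w^0)_t=M^0(w-w^0)+\epsilon\nu\Delta w+(M-M^0)w .$$
Treat this as an ODE in $t$. By (3.3) and (3.4), $w-w^0$ is bounded in $C^{K-2}(\mathbb B_{0.8})$ by $C_\theta\eta|w_0|_{K,1}$. It is also bounded in $C^K(\mathbb B_{0.8})$ by $C_\theta|w_0|_{K,1}$. Interpolation gives
$$\|w-w^0\|_{C^{K-1}(\mathbb B_{0.8})}\le C_\theta\sqrt\eta\,|w_0|_{K,1}.$$

*Step 4: the exterior.* By (3.4), $|M|\le C$ for $|z|>\frac14$. So (2.3) gives $|w|\le(C+C_\theta\sqrt\eta)\|w_0\|_\infty$ for $|z|>\frac12$. The map $Z_\rho$ multiplies this bound by $\rho^m$. Together with Steps 2 and 3,
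$$|Z_\rho w|_{K-1,3}\le C\theta^c|w_0|_{K-1,1}+C_\theta\sqrt\eta\,|w_0|_{K,1}+C_\theta|J(W_1)-J(W_2)|.\tag{3.5}$$

*Step 5: the top derivative.* Use (2.4) with $j=K$, $t_1=1-\rho$, $\mathcal O=\mathbb B_{0.8}$ and $\mathcal O'=\mathbb B_{1/2}$. By (3.4), $\mathcal I\le C\rho^{-c_0C_1}$. The sources contain at most $K-1$ derivatives of $w$, so (3.3) applies to them. Rescaling gains a factor $\rho^{K/n}$. By the choice of $K$,
$$\sup_{\mathbb B_3}|\nabla^KZ_\rho w|\le C\theta\sup_{\mathbb B_1}|\nabla^Kw_0|+C_\theta|w_0|_{K-1,1}.\tag{3.6}$$

Choose $\theta$ with $C\theta^c\le\frac1{16}$, then $\vartheta$ with $C_\theta\vartheta\le\frac1{16}$, and then $\eta$ with $C_\theta\sqrt\eta\le\vartheta/8$. Adding (3.5) and $\vartheta$ times (3.6) gives (3.2), with $\eta_1=\vartheta\eta$. ∎

Put $S=-\log\theta$. To apply the proposition to (1.1), note that for any length $l>0$ and phase $\alpha$, the function
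$$\Psi(z,t')=h^{ma}e^{-i\alpha}\psi(\xi+lz,\ t+ht')\tag{3.7}$$
solves (2.1) with $\epsilon=h/l^2$ and $g=\gamma h$.

## 4. Blowup for all parameters

### The variables $v$ and $\varphi$

Where $\Psi\ne0$, write $\Psi=\kappa v^{-ma}e^{im\varphi}$. With $L=a\log v-i\varphi$, equation (2.1) becomes
$$a\frac{v_t+1}{v}-i\varphi_t=\epsilon\nu\,(\Delta L-m\nabla L\cdot\nabla L)+\frac gm .$$
Take the real part, and then the imaginary part after multiplying by $\bar a$. This gives
$$v_t=-1+\epsilon\mathcal F(v,\varphi)+\frac{gv}m,\qquad \varphi_t=\epsilon\mathcal G(v,\varphi)+\frac{g\delta}m,\tag{4.1}$$
where
$$\mathcal F=(1-\beta\delta)\Delta v-m\flat\frac{|\nabla v|^2}{v}+\beta v\Delta\varphi-2(k-\beta)\nabla v\cdot\nabla\varphi+mv|\nabla\varphi|^2,$$
$$\mathcal G=-A\beta\frac{\Delta v}v+Ak\frac{|\nabla v|^2}{v^2}+(1+\beta\delta)\Delta\varphi-2mA\frac{\nabla v\cdot\nabla\varphi}v+m(\delta-\beta)|\nabla\varphi|^2 .$$

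### The shooting argument

Let a parameter $\zeta$ range over a closed ball of $\mathbb R^N$. Let $X\in\mathbb R^N$ and $r>0$ be $C^1$ functions of time that depend continuously on $\zeta$. The exit time is the first time, possibly the initial one, at which $|X|\ge r$. Suppose that:

- the functions can be continued as long as no exit has occurred, and slightly beyond the exit time;
- $(|X|-r)'>0$ at the exit time if $|X|=r$ there;
- on the boundary sphere the exit is immediate, and $X/|X|$ has nonzero degree.

Then some $\zeta$ never exits. Otherwise the exit time would be continuous in $\zeta$, and the value of $X/|X|$ at that time would extend a map of nonzero degree to the ball.

### Proof of Theorem C

Put $W(z,s)=h^{ma}\psi(h^{1/n}z,t)$ and $s_0=-\log T$. Let
$$X(s)=J(W(s))-J(F_P),\qquad r=h^{1/4}.$$
Take $\chi\in C_c^\infty(\mathbb B_2)$ equal to $1$ on $\mathbb B_1$, and a large number $l_0$. Let $\zeta=(\pi,\phi)$, where $\pi$ is a real polynomial of degree at most $n$, $\phi\in\mathbb R$, and $|\zeta|\le T^{1/4}$. Choose the data
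$$W(z,s_0)=\chi(z/l_0)F_P+\chi(z)\big(\kappa(1+P+\pi)^{-ma}e^{im\phi}-F_P\big).$$
Then $X(s_0)=\zeta$. The quantity $E(s)=\|W(s)-F_P\|_1$ satisfies $E(s_0)\le C(l_0^{-nm}+T^{1/4})$.

Use (3.7) with $l=h^{1/n}$. Then $\epsilon=h^{1-2/n}\le h^{1/2}$ and $Z_\rho\Psi=W(s-\log\rho)$. If $E(s)\le\eta_1$ and $|X(s)|\le r$, then (3.2) gives
$$E(s+S)\le\tfrac14E(s)+Ce^{-s/4}.$$
For $l_0$ large and $T$ small, this can be iterated up to the exit time. Using (3.1) between the steps, we see that the solution exists beyond the exit time, and that until then
$$\|W(s)-F_P\|_{1/2}\le C(l_0^{-nm}+T^{1/4})\,e^{-c(s-s_0)}.\tag{4.2}$$
The same proposition gives continuous dependence on $\zeta$.

By (4.1) and (4.2), the variables $(v,\varphi)$ of $W$ satisfy
$$v_s=v-\tfrac1nz\cdot\nabla v-1+O(h^{1/2}),\qquad \varphi_s=-\tfrac1nz\cdot\nabla\varphi+O(h^{1/2})$$
in $C^n$ near $0$. Hence $X_s=\Lambda X+O(h^{1/2})$, where $\Lambda$ is diagonal with entries $1-j/n$ $(0\le j\le n)$ and $0$. All entries are nonnegative. When $|X|=r$ and $T$ is small, we get
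$$(|X|-r)_s\ge\tfrac14h^{1/4}-Ch^{1/2}>0 .$$

So some $\zeta$ never exits, and (4.2) holds for all $s\geq s_0$. This gives blowup at $(0,T)$ with the stated profile. Since $F_P\to0$ at infinity, Lemma 2 excludes other blowup points. ∎

## 5. The equation for the Hessian

From now on $n=2$. Fix $(\xi,T)$, write $\psi=\kappa v^{-ma}e^{im\varphi}$ near $\xi$, and define
$$B(s)=\tfrac12\nabla^2v(\xi,t),\qquad \alpha(s)=m\varphi(\xi,t).$$
For a constant $\epsilon\in(0,1]$ put
$$V(z,s)=h^{-1}v(\xi+\sqrt{h/\epsilon}\,z,t),\qquad \Phi(z,s)=\varphi(\xi+\sqrt{h/\epsilon}\,z,t).$$
By (4.1),
$$V_s=V-\tfrac12z\cdot\nabla V-1+\epsilon\mathcal F(V,\Phi)+\frac{\gamma hV}m,\qquad \Phi_s=-\tfrac12z\cdot\nabla\Phi+\epsilon\mathcal G(V,\Phi)+\frac{\gamma\delta h}m .$$

A subscript $j$ on $V,\Phi,\mathcal F,\mathcal G$ denotes the homogeneous Taylor term of degree $j$ at $z=0$. Let
$$P=V_2=\epsilon^{-1}z^TBz,\qquad u=(V_0-1,V_1,V_3,\dots,V_6,\Phi_1,\dots,\Phi_6).$$
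In this section we assume that $h\le 1$, that $|V_0-1|\le\frac12$, and that the $8$-jets of $V$ and $\Phi-\Phi_0$ are bounded. Then
$$P_s=O(\epsilon+h),\qquad u_s=\Lambda u+\epsilon\,\mathbf g+O(h),\tag{5.1}$$
$$\alpha_s=m\epsilon\mathcal G_0+\gamma\delta h=-2mA\beta\operatorname{tr}B+O(\epsilon|u|+h).\tag{5.2}$$
Here $\mathbf g$ is a smooth function of the $8$-jets. The matrix $\Lambda$ acts by $1-j/2$ on the $V_j$ component and by $-j/2$ on $\Phi_j$. All its eigenvalues have modulus at least $\frac12$.

We write $O_j$ for a smooth function of $(P,u)$ that vanishes to order $j$ at $u=0$, with derivatives bounded uniformly in $\epsilon$ and the parameters. Put
$$\mathcal C(P)u=(1-\beta\delta)\Delta V_4+\beta\big(\tfrac12\Delta\Phi_4+P\Delta\Phi_2\big)-2(k-\beta)\nabla P\cdot\nabla\Phi_2 .$$
Define a symmetric matrix $\tilde B$ by
$$\epsilon^{-1}z^T\tilde Bz=P+\epsilon\,\mathcal C(P)u .$$
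Each term of $\mathcal C$ has exactly two derivatives, so $\tilde B$ does not depend on the choice of $\epsilon$. We may therefore apply the next lemma with a different $\epsilon$ at each time.

**Lemma 4.** Let $\mathcal N(B)=-\mu B^2-\Gamma_1B^3-\Gamma_2(\operatorname{tr}B)B^2$. Then $\tilde B=B+\epsilon^2O_1$, and
$$\tilde B_s=\mathcal N(\tilde B)+\epsilon^2O_2+\epsilon^3O_1+\flat\epsilon^2O_1+\flat\epsilon^3O_0+O(\epsilon h).\tag{5.3}$$

*Proof.* We have $P_s=\epsilon\mathcal F_2+O(h)$. The formula for $\mathcal F$ gives
$$\mathcal F_2=-m\flat|\nabla P|^2+\Big[(1-\beta\delta)\Delta V_4+\beta(\Delta\Phi_4+P\Delta\Phi_2)-2(k-\beta)\nabla P\cdot\nabla\Phi_2\Big]+\flat O_1+O_2 .$$
The bracket equals $-\mathcal C(P)\Lambda u$, so it cancels when we differentiate $P+\epsilon\mathcal C(P)u$.

Only the components $\mathcal F_4,\mathcal G_2,\mathcal G_4$ of $\mathbf g$ enter $\mathcal C(P)\mathbf g$, and they depend only on $(P,u)$. Therefore
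$$\big(P+\epsilon\mathcal C(P)u\big)_s=-\epsilon m\flat|\nabla P|^2+\epsilon^2\mathcal C(P)\mathbf g|_{u=0}+\epsilon O_2+\epsilon^2O_1+\flat\epsilon O_1+O(h).\tag{5.4}$$

Let $q_j=z^T(B/\epsilon)^jz$ and $e_j=\operatorname{tr}\big((B/\epsilon)^j\big)$. Then $P=q_1$, $\Delta q_j=2e_j$ and $\nabla q_i\cdot\nabla q_j=4q_{i+j}$. At $u=0$ we may evaluate on $V=1+P$ and constant $\Phi$. This gives $\mathcal F_4=4m\flat q_1q_2$ and
$$\mathcal G=-\frac{2A\beta e_1}{1+q_1}+\frac{4Akq_2}{(1+q_1)^2},$$
so that
$$\mathcal G_2=2A\beta e_1q_1+4Akq_2,\qquad \mathcal G_4=-2A\beta e_1q_1^2-8Akq_1q_2 .$$
Using $\Delta(q_1^2)=4e_1q_1+8q_2$ and $\Delta(q_1q_2)=2e_1q_2+2e_2q_1+8q_3$, we find
$$\tfrac12\Delta\mathcal G_4+P\Delta\mathcal G_2=-8A(\beta+k)e_1q_2-32Akq_3,\qquad \nabla P\cdot\nabla\mathcal G_2=8A\beta e_1q_2+16Akq_3 .$$
Hence
$$\mathcal C(P)\mathbf g|_{u=0}=-32Ak^2q_3-8A\beta(3k-\beta)e_1q_2+\flat O_0 .$$
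Multiplying (5.4) by $\epsilon$ gives (5.3) with $\mathcal N(B)$ in place of $\mathcal N(\tilde B)$. The difference between these is of the form $\epsilon^3O_1$. ∎

## 6. Trapping

Fix an admissible pair $(\beta_0,\delta_0)$ and a positive definite form $P_0=z^TB_0z$ with $\operatorname{tr}B_0=d$. We say that $\psi$ is **$(P_0,\eta)$-prepared** at time $t_0$ if, for some $x_0$, $\alpha_0$ and $h_0,\epsilon_0\in(0,\eta)$,
$$\big|h_0^{ma}e^{-i\alpha_0}\psi(x_0+\sqrt{h_0/\epsilon_0}\ \cdot\,,t_0)-F_{P_0}\big|_{K,2}<\eta .$$

In this section we use the time-dependent scale $\epsilon(s)=\operatorname{tr}B(s)/d$, and we put
$$P(s)=\frac{z^TB(s)z}{\epsilon(s)},\qquad W(z,s)=h^{ma}e^{-i\alpha(s)}\psi\big(\xi+\sqrt{h/\epsilon(s)}\,z,t\big).$$

**Proposition 5.** Let $\eta$ be sufficiently small, and let $|\beta-\beta_0|+|\delta-\delta_0|<\eta$. Let $\psi$ be $(P_0,\eta)$-prepared at time $t_0$. If $\flat<0$ and $d\ge2$, assume also that $B_0=I$ and $b_*\le\epsilon_0$.

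Then $\psi$ blows up at a time $T$, at a single point $\xi$, where
$$|T-t_0-h_0|\le\sqrt\eta\,h_0,\qquad |\xi-x_0|\le\sqrt{\eta h_0/\epsilon_0}.$$
For all large $s$,
$$\|W(s)-F_{P(s)}\|_{5/2}\le C\epsilon(s),\tag{6.1}$$
and
$$B(s)=\begin{cases}(\mu s)^{-1}I+O(s^{-2}\log s),&\flat>0,\\ (2\Gamma s)^{-1/2}I+O(s^{-1}),&\flat=0,\\ b_*I+O(b_*^2),&\flat<0.\end{cases}\tag{6.2}$$
The constants in (6.1) and in the last line of (6.2) do not depend on $\eta$, on $\flat$, or on the solution.

*Proof.* *Step 1: the shooting parameters.* For $\zeta=(\zeta_0,\zeta')\in\mathbb R^{1+d}$ with $|\zeta|\le\sqrt\eta$, put
$$T=t_0+h_0(1+\zeta_0),\qquad \xi=x_0+\sqrt{h_0/\epsilon_0}\,\zeta',\qquad s_0=-\log(T-t_0).$$
Let $E(s)=\|W(s)-F_{P(s)}\|_1$. Let $X=(V_0-1,\nabla V(0))$, computed with $\epsilon=\epsilon(s)$. By the choice of $P$ and $\alpha$, the components of $X$ are the only components of $J(W)-J(F_P)$ that can be nonzero.

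Since $\psi$ is prepared, at $s=s_0$ we have
$$B=\epsilon_0(B_0+O(\eta)),\qquad X=(-\zeta_0,\,2B_0\zeta')+O(\eta),\qquad E\le C\sqrt\eta.\tag{6.3}$$
Put $r=C_*(\epsilon+h)$, where $C_*$ is fixed in Step 4. Consider an interval $[s_0,s_1]$ on which $|X|\le r$ and
$$B>0,\qquad \operatorname{cond}B\le2\operatorname{cond}B_0,\qquad \epsilon\le\sqrt\eta.\tag{6.4}$$
Here $\operatorname{cond}$ is the ratio of the largest to the smallest eigenvalue. Under (6.4), $P(s)$ lies in a fixed compact set $\mathcal P$.

*Step 2: control of $W$.* Suppose $E(s)$ is small. Apply Proposition 3 to (3.7) with $l=\sqrt{h/\epsilon(s)}$, comparing with $\Psi^{P(s)}$.

By (3.1), the assumptions of Section 5 hold on $[s,s+2S]$ with the frozen value $\epsilon=\epsilon(s)$. By (5.1) and (5.2), $B/\epsilon(s)$ and $\alpha$ change by $O(\epsilon+h)$ on this interval. So $W(s-\log\rho)$ differs from $Z_\rho\Psi$ only by a dilation factor and a phase factor, both $1+O(\epsilon+h)$. These change $F_P$ by $O(\epsilon+h)$. Thus (3.1) and (3.2) give
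$$\|W(s')-F_{P(s')}\|_{1/4}\le C(E+\epsilon+h)(s)\qquad(0\le s'-s\le2S),$$
$$\|W(s')-F_{P(s')}\|_{5/2}\le\tfrac12E(s)+C(\epsilon+h)(s)\qquad(S\le s'-s\le2S).$$

Put $\tau(s)=\sqrt\eta\,e^{-c(s-s_0)}$, with $c>0$ so small that $h\le\tau$ and $(\epsilon+\tau)(s)\le\frac32(\epsilon+\tau)(s')$ over each step. Every $s\ge s_0+S$ can be reached from $s_0$ by steps of length between $S$ and $2S$. By induction,
$$\|W(s)-F_{P(s)}\|_{5/2}\le C(\epsilon+\tau)(s)\qquad(s_0+S\le s\le s_1).\tag{6.5}$$
The same bound holds in $\|\cdot\|_{1/4}$ on all of $[s_0,s_1]$. The right side is $O(\sqrt\eta)$, so the smallness needed at each step is preserved. The solution extends at least to $s_1+S$, and $|u|\le C(\epsilon+\tau)$.

*Step 3: control of $B$.* Let $b=b_+$ and $b_-$ be the largest and smallest eigenvalues of $\tilde B$. They are locally Lipschitz and comparable to $\epsilon$. Put
$$\ell=\log(b_+/b_-),\qquad \Omega=|\mu|\epsilon+\epsilon^2 .$$
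By Lemma 4, for almost every $s$,
$$(\log b_\pm)'=-b_\pm\big(\mu+\Gamma_1b_\pm+\Gamma_2\operatorname{tr}\tilde B\big)+O(\epsilon\Omega+\tau),\tag{6.6}$$
$$\ell'=-(b_+-b_-)\big(\mu+\Gamma_1(b_++b_-)+\Gamma_2\operatorname{tr}\tilde B\big)+O(\epsilon\Omega+\tau).\tag{6.7}$$
We use the following consequence of $\int\tau\le C\sqrt\eta$. If a function $x(s)$ satisfies $x'\le C\tau$ whenever $x\ge x_1$, then $x\le\max(x(s_0),x_1)+C\sqrt\eta$.

*Case $\flat\ge0$.* We have
$$\mu+\Gamma_1b+\Gamma_2\operatorname{tr}\tilde B\ge c(\mu+\epsilon).$$
If $(\beta_0,\delta_0)$ is subcritical, this holds because $\epsilon$ is small. If it is critical, it holds because $\Gamma_1b+\Gamma_2\operatorname{tr}\tilde B\ge\min(\Gamma_1,\Gamma)\,b$. Since $\Gamma_1\ge0$, we obtain
$$(\log b)'\le-c\Omega+C\tau,\tag{6.8}$$
$$\ell'\le-\Omega(c\ell-C\epsilon)+C\tau.\tag{6.9}$$
Hence $b\le C\eta$ and $\ell\le\ell(s_0)+C\sqrt\eta$. This strictly improves (6.4).

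*Case $\flat<0$.* Now $(\beta_0,\delta_0)$ is critical and $b_*\le C\eta$. Also $\Omega$ is comparable to $b(b+b_*)$. Equation (6.6) reads
$$(\log b)'=-\Gamma b(b-b_*)+O\big((\ell+\epsilon)\Omega+\tau\big).\tag{6.10}$$
If $d=1$, then $\ell=0$. If $d\ge2$, put $\sigma_0=\min\{\frac12,\frac{\Gamma_1}{4\Gamma}\}$ and add the bootstrap assumptions
$$\ell\le\eta^{1/4},\qquad b\ge(1-\sigma_0)b_* .$$
They hold strictly at $s_0$, where $\ell=O(\eta)$. Under them, the second factor in (6.7) is
$$\Gamma(b-b_*)+\Gamma_1b+O(\ell b)\ge\tfrac14\Gamma_1b ,$$
and $\Omega$ is comparable to $b^2$. So (6.9) holds again, and $\ell\le C\sqrt\eta$.

In every dimension, (6.10) now gives $(\log b)'\le C\tau$ when $b\ge2b_*$, and $(\log b)'\ge-C\tau$ when $b\le(1-\sigma_0/2)b_*$. Thus $b\le C\eta$. For $d\ge2$ we also get $b\ge(1-\sigma_0/2)e^{-C\sqrt\eta}b_*$. All the bootstrap assumptions are strictly improved.

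In both cases, therefore, the estimates above hold for as long as $|X|\le r$.

*Step 4: shooting.* By (5.1), $(\log\epsilon)'=O(\epsilon+h)$ and
$$X_s=\operatorname{diag}(1,\tfrac12,\dots,\tfrac12)X+O(\epsilon+h).$$
The error includes the term $-\frac12(\log\epsilon)'\nabla V(0)$ caused by the varying scale. These two estimates use only a fixed bound on the jets. Their constants are therefore independent of $C_*$ once $\eta$ is small.

When $|X|=r$, we get
$$(|X|-r)'\ge\big(\tfrac12C_*-C-Cr\big)(\epsilon+h)>0,$$
if $C_*$ is chosen large and then $\eta$ small. On the sphere $|\zeta|=\sqrt\eta$, (6.3) shows that the exit is immediate and that $X/|X|$ has degree $-1$.

So some $\zeta$ never exits. For this $(\xi,T)$, (6.5) holds for all $s\ge s_0+S$. Hence $\psi$ blows up at $(\xi,T)$. Near any other point, $|z|=|x-\xi|\sqrt{\epsilon/h}\to\infty$, so $h^m|\psi|\le C\sqrt\eta$ for $t$ close to $T$. Lemma 2 shows that there is no other blowup point.

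*Step 5: asymptotics.* From $(\log\epsilon)'=O(\epsilon+h)$ we get $1/\epsilon=O(s)$. So $\tau\le\epsilon^4$ for large $s$, and $\tau$ can be absorbed in the other error terms. This proves (6.1).

If $\flat>0$, then (6.8) gives $\epsilon=O(1/s)$. Lemma 4 gives $(\tilde B^{-1})'=\mu I+O(1/s)$. Hence $\tilde B^{-1}=\mu sI+O(\log s)$.

If $\flat=0$, then (6.6) and (6.8) show that $\epsilon$ is comparable to $s^{-1/2}$, and
$$(1/b_\pm)'=\Gamma_1b_\pm+\Gamma_2\operatorname{tr}\tilde B+O(\epsilon^2).$$
The function $x=1/b_--1/b_+\geq0$ satisfies $x'=-\Gamma_1b_+b_-x+O(\epsilon^2)$, so it is bounded. Thus $b_+-b_-=O(1/s)$. It follows that $(b^{-2})'=2\Gamma+O(s^{-1/2})$, and $b^{-2}=2\Gamma s+O(\sqrt s)$.

If $\flat<0$, then (6.10) and $\ell+\epsilon\le C\sqrt\eta$ show that $b$ eventually enters $[b_*/2,2b_*]$ and stays there. Then (6.9) gives $\ell\le Cb_*$ for large $s$. Finally (6.10) gives $|b-b_*|\le Cb_*^2$ for large $s$.

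Since $\tilde B-B=O(\epsilon^3)$, this proves (6.2). ∎

For $\flat\ge0$, the estimates (6.1) and (6.2) give the profile in the definition of standard blowup. Integrating (5.2) gives the phase. The next section treats $\flat<0$.

## 7. Convergence to a self-similar solution

Let $\flat<0$. We now use the constant scale $\epsilon=b_*$, and put $W(z,s)=U(z/\sqrt\epsilon,s)$. By Proposition 5, for large $s$,
$$\|W(s)-F\|_2\le C\epsilon.\tag{7.1}$$
In particular $u=O(\epsilon)$ and $\tilde B=\epsilon I+O(\epsilon^2)$. Also $\flat=O(\epsilon)$.

**Lemma 6.** Let $\epsilon$ be sufficiently small. Let $W_1,W_2$ come from two solutions with the same $(\beta,\delta)$, possibly with different $\gamma$, and suppose that both satisfy (7.1) for $s\ge s_1$. Put
$$D(s)=\sup_{s'\ge s}\|W_1(s')-W_2(s')\|_1+\epsilon^{-3}e^{-s}.$$
Then $D(s+C\epsilon^{-2})\le\frac12D(s)$ for all $s\ge s_1$.

*Proof.* Let $[\,\cdot\,]$ denote the difference of a quantity between the two solutions. By (5.1) and (5.2),
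$$[u]_s=\Lambda[u]+O(\epsilon D),\qquad [\alpha]_s=O(\epsilon D).$$
Integrate the components with negative eigenvalue forward from $s$. The components with positive eigenvalue are bounded, so we may integrate them backward from $+\infty$. Since $D$ is nonincreasing, for $\sigma\ge0$ we get
$$|[u](s+\sigma)|\le C(e^{-\sigma/2}+\epsilon)D(s).\tag{7.2}$$

Since $\mu=-\Gamma\epsilon$, the derivative of $\mathcal N$ at $\epsilon I$ is
$$H\mapsto-\epsilon^2\big(\Gamma_1H+\Gamma_2(\operatorname{tr}H)I\big).$$
This map is self-adjoint. Its eigenvalue is $-\Gamma_1\epsilon^2$ on traceless matrices and $-\Gamma\epsilon^2$ on multiples of $I$. Both are negative. At matrices $\epsilon I+O(\epsilon^2)$, the derivative differs from this map by $O(\epsilon^3)$.

Because $u=O(\epsilon)$ for both solutions,
$$|[O_2]|\le C\big(\epsilon|[u]|+\epsilon^2D\big),\qquad |[O_1]|\le C\big(|[u]|+\epsilon D\big),\qquad |[O_0]|\le CD .$$
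By (5.3), the matrix $H=[\tilde B]/\epsilon$ therefore satisfies
$$|H|'\le-c\epsilon^2|H|+C\epsilon^2|[u]|+C\epsilon^3D .$$
With (7.2), this gives $|H(s+\sigma)|\le C(e^{-c\epsilon^2\sigma}+\epsilon)D(s)$. Moreover $|[P]|\le C|H|+C\epsilon D$. Since $J(W)=(V_0+V_1+P,\,0)$, we conclude that
$$|[J(W)](s+\sigma)|\le C(e^{-c\epsilon^2\sigma}+\epsilon)D(s).$$

Apply (3.2) at time $s+\sigma$, with $\rho=\theta$ and reference polynomial $|z|^2$. The phase corrections of the two solutions over this step differ by $O(\epsilon D(s))$. Hence
$$\|(W_1-W_2)(s+\sigma+S)\|_1\le\big(\tfrac14+Ce^{-c\epsilon^2\sigma}+C\epsilon\big)D(s).$$
For small $\epsilon$ and all $\sigma\ge C\epsilon^{-2}$, the right side is at most $\frac38D(s)$. Over the same time the term $\epsilon^{-3}e^{-s}$ decreases by a factor of at least $8$. ∎

Take $W_1=W$ and $W_2=W(\cdot+\sigma)$ with $\sigma\ge0$. The shift corresponds to a rescaled solution with $\gamma$ replaced by $\gamma e^{-\sigma}$. Lemma 6 holds uniformly in $\sigma$, so $W(s)$ is Cauchy, and
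$$\|W(s)-W_*\|_1=O(e^{-c\epsilon^2s})$$
for some limit $W_*$. By Lemma 6 again, $W_*$ does not depend on the solution or on $\gamma$. Applying this to rotated solutions shows that $W_*$ is radial. Put $Q(y)=W_*(\sqrt\epsilon\,y)$.

By the first equality in (5.2), $\alpha_s$ converges at the same rate to a number $\omega$ determined by $W_*$. By the second, $\omega=-2mdA\beta b_*+O(b_*^2)$. This is standard blowup for $\flat<0$. **Thus every solution in Proposition 5 has standard blowup.**

### Proof of Theorem A

Fix $\eta$ as above for $P_0=|z|^2$, and take $(\beta,\delta)$ so close to $(\beta_0,\delta_0)$ that $b_*\ll\eta$. For $h_0<\eta$, the function $h_0^{-ma}F(\sqrt{b_*/h_0}\,x)$ is prepared with $\epsilon_0=b_*$. So Proposition 5 applies to at least one solution, and $Q$ and $\omega$ exist. The bound on $Q-F(\sqrt{b_*}\,\cdot)$ follows from (7.1).

The function $U$ satisfies
$$U_s=\nu\Delta U-\tfrac12y\cdot\nabla U-(ma+i\alpha_s+\gamma h)U+N(U).$$
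Average over $[s,s+1]$ and let $s\to\infty$. This gives (1.2) in the sense of distributions. By elliptic regularity, $Q$ is $C^2$, and smooth where it does not vanish.

Consequently
$$\psi_*(x,t)=(1-t)^{-ma-i\omega}\,Q\big(x/\sqrt{1-t}\big)$$
solves (1.1) with $\gamma=0$. Since $\limsup_{|y|\to\infty}|Q|\le Cb_*$, Lemma 2 shows that $\psi_*$ stays bounded on $|x|=1$ as $t\to1$. This means that $Q(y)=O(|y|^{-2m})$. ∎

## 8. Proof of Theorem B

**Being prepared at a time $t_0>0$ is an open condition.** The kernel $G_t$ depends continuously on $\beta$ in $L^1$, uniformly in $t$ by scaling. By Gronwall's inequality, the solution on $[0,t_0]$ depends continuously in $L^\infty$ on $(\psi_0,\beta,\delta)$. Interior parabolic estimates upgrade this to continuity in $C^K$ on compact sets where $\psi(t_0)\ne0$. For small $\eta$, the closed ball in the definition of preparedness is such a set.

**Large single peaks become prepared.** This step works for any parameters. Where $f\ne0$, write $f=\kappa v_f^{-ma}e^{im\varphi_f}$, with $\varphi_f$ smooth near $x_0$. Put
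$$T_f=v_f(x_0),\qquad \tfrac12\nabla^2v_f(x_0)=b_fB_0,\qquad \operatorname{tr}B_0=d .$$
Let $\eta$ be given by Proposition 5 for this $B_0$.

The solution of $\Psi_t=N(\Psi)$ with data $f$ is $\Psi^0=\kappa(v_f-t)^{-ma}e^{im\varphi_f}$, extended by $0$ where $f=0$. By Taylor's theorem, as $\rho\to0$,
$$\rho^{ma}e^{-im\varphi_f(x_0)}\Psi^0\big(x_0+\sqrt{\rho/b_f}\,z,\ T_f-\rho\big)\longrightarrow F_{P_0}(z)\quad\text{in }C^K_{\rm loc}.$$
Since $f$ is a single peak, $v_f-T_f\ge c\min(|x-x_0|^2,1)$. So the left side is bounded by $C(1+\min(|z|^2,1/\rho))^{-m}$, and the convergence is also uniform on $\mathbb R^d$. Fix a small $\rho$ for which the distance in $|\cdot|_{K,2}$ is less than $\eta/2$.

If $\psi_0=\lambda f$, then $\Psi(x,t)=\lambda^{-1}\psi(x,\lambda^{1-p}t)$ solves (2.1) with $\epsilon=\lambda^{1-p}$, $g=\gamma\lambda^{1-p}$ and data $f$. The functions $f$ and $N(\Psi^0(t))$, for $t\le T_f-\rho$, are bounded and have a common modulus of continuity. Duhamel's formula and Gronwall's inequality therefore give $\Psi\to\Psi^0$ uniformly on $\mathbb R^d\times[0,T_f-\rho]$ as $\lambda\to\infty$.

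As in Step 1 of Proposition 3, $\Psi$ is bounded in $C^{K+1}$ near $x_0$, uniformly in $\lambda$. So the convergence holds in $C^K$ there. For large $\lambda$, the solution $\psi$ is thus $(P_0,\eta)$-prepared at $t_0=\lambda^{1-p}(T_f-\rho)$, with $h_0=\lambda^{1-p}\rho$ and $\epsilon_0=\lambda^{1-p}b_f$.

**Part 1.** At $(\beta_0,\delta_0)$ we have $\flat\ge0$. So Proposition 5 applies to the data $\lambda f$ and gives standard blowup at some $(\xi,T)$. By (6.1) and (6.2),
$$|W(s)-F|_{K,2}\to0,\qquad \epsilon(s)\to0,\qquad h/\epsilon(s)\to0 .$$
Let $\eta'$ be the constant of Proposition 5 for $B_0=I$. At every time $t_0$ sufficiently close to $T$, the solution is $(|z|^2,\eta')$-prepared, with $x_0=\xi$, $h_0=T-t_0$ and $\epsilon_0=\epsilon(-\log h_0)$.

Fix such a $t_0$. By openness, the same holds for all nearby $(\psi_0,\beta,\delta)$. After shrinking the neighbourhood, we also have $b_*\le\epsilon_0$ wherever $\flat<0$. So all these solutions have standard blowup. Their blowup times and points lie within $h_0$ and $\sqrt{h_0/\epsilon_0}$ of $T$ and $\xi$. Letting $t_0\to T$ proves the continuity statement.

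**Part 2.** If $d=1$, then $P_0=z^2$ for every $f$, so $\eta$ does not depend on $f$. Proposition 5 has no additional hypothesis in this case. The first two paragraphs of this section therefore apply at each $(\beta,\delta)$ in a fixed neighbourhood of $(\beta_0,\delta_0)$.

**Part 3.** The bound (7.1) passes to the limit $W_*$. Since $b_*\ll\eta$, the solution $\psi_*$ with data $Q$ is $(|z|^2,\eta)$-prepared at times close to $1$, with $\epsilon_0=b_*$. Openness and Proposition 5 complete the proof. ∎
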